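\documentclass{amsart}
\usepackage[margin=1.25in]{geometry}
\usepackage{amsfonts,amssymb,amsmath,amsthm,mathtools}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand*{\dif}{\mathop{}\!\mathrm{d}}
\newcommand{\na}{\nabla}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\dv}{div}
\def \fein {f_{\rm in}}
\def \p {\partial}
\def \R {\mathbb{R}}
\def \T {\mathbb{T}}
\def \D {\mathbb{D}}
\def \Le {\mathbb{P}}
\def \PP {\mathcal{P}}
\def \HH {\mathcal{H}}
\def \GG {\mathcal{G}}
\def \TT {\mathcal{T}}
\def \cA {\mathcal{A}}
\def \hA {\widehat{A}}
\def \ep {\varepsilon}

\title[Diffusion asymptotics with large temperature variations]{Diffusion asymptotics of the Boltzmann equation with large temperature variations}
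\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the diffusion limit of the time-dependent hard-sphere Boltzmann equation in three dimensions for temperature variations of arbitrary size. Every smooth periodic solution of the ghost effect system is the limit of nonnegative solutions of the Boltzmann equation, on any compact time interval on which it exists. If the fluid solution tends to a constant state, the convergence is uniform for all times, and the kinetic solutions relax at an exponential rate independent of the Knudsen number. The proof rests on a modified entropy that follows the displacement of the gas by sound waves.
\end{abstract}
\maketitle

\section{Introduction}\label{intro}
Let $Q$ be the symmetrized collision operator of hard spheres,
\begin{align*}
Q(f,g)(v):=\frac12\int_{\R^3\times\mathbb{S}^2}|v-v_*|\left(f'g'_*+g'f'_*-fg_*-gf_*\right)\dif v_*\dif\sigma.
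\end{align*}
Here $\dif\sigma$ is the uniform probability measure, and $f_*,f',f'_*$ are the values of $f$ at $v_*$ and at $\frac12(v+v_*\pm|v-v_*|\sigma)$. With $\T^3:=\R^3/\mathbb{Z}^3$, we study the solution $f_\ep=f_\ep(t,x,v)$ of the Boltzmann equation in the diffusive scaling,
\begin{align}\label{boltz}
\left\{
\begin{aligned}
\ &\ep\p_tf_\ep+v\cdot\na_xf_\ep=\ep^{-1}Q(f_\ep,f_\ep)\quad{\rm in\ }\R_+\times\T^3\times\R^3,\\
\ &\,f_\ep|_{t=0}=\fein\quad{\rm in\ }\T^3\times\R^3.
\end{aligned}
\right.
\end{align}
Its density, bulk velocity and temperature are denoted by $\rho_\ep,u_\ep,\theta_\ep$. We do not assume that $f_\ep$ is close to a global Maxwellian. When the pressure is constant to leading order and $u_\ep=O(\ep)$, the formal limit $(\rho,u,\theta)$ of $(\rho_\ep,\ep^{-1}u_\ep,\theta_\ep)$ solves the \emph{ghost effect system}
\begin{align}\label{ghost}
\left\{
\begin{aligned}
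\ &\rho\theta=1,\qquad \p_t\rho+\dv(\rho u)=0,\qquad \tfrac52\dv u=\dv(\kappa\na\theta),\\
\ &\p_t(\rho u)+\dv(\rho u\otimes u)+\na\varpi=\dv(\lambda\D u-\Sigma).
\end{aligned}
\right.
\end{align}
The constant pressure has been normalized to one, $\varpi$ is a Lagrange multiplier, and
\begin{gather*}
\kappa:=\kappa_0\sqrt\theta,\qquad \lambda:=\lambda_0\sqrt\theta,\qquad \D u:=(\na u+\na u^{\rm T})^\circ,\\
\Sigma:=\gamma_1\theta(D^2\theta)^\circ+\gamma_2(\na\theta\otimes\na\theta)^\circ,
\end{gather*}
where $^\circ$ denotes the traceless part. The numerical constants $\kappa_0,\lambda_0>0$ and $\gamma_1,\gamma_2\in\R$ are defined in Lemma~\ref{fluxes}. To a solution of \eqref{ghost} we associate
\begin{align*}
M:=\rho\,(2\pi\theta)^{-3/2}e^{-|v|^2/(2\theta)},\qquad L:=2Q(M,\cdot),\qquad F_1:=\theta^{-1}(u\cdot v)M+L^{-1}(v\cdot\na_xM).
\end{align*}
We fix an integer $m\ge2$ and a number $0<a<(4\sup\theta)^{-1}$, and set $\la v\ra:=(1+|v|^2)^{1/2}$ and
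\begin{align*}
\HH:=H^m\big(\T^3;L^2(\R^3,e^{2a|v|^2}\dif v)\big).
\end{align*}

The first theorem derives \eqref{ghost} from \eqref{boltz}. It places no restriction on the ratio $\sup\theta/\inf\theta$, on the size of $\na\theta$ and $u$, or on the length of the time interval.

\begin{theorem}\label{asympto}
Let $(\theta,u)$ be a smooth solution to \eqref{ghost} on $[0,T]\times\T^3$ with $\theta>0$. There are constants $C,N,\ep_0>0$ and nonnegative functions $f^0_\ep\in\HH$ with the following property. For any $\ep\in(0,\ep_0]$ and any $\fein\ge0$ with $\|\fein-f_\ep^0\|_\HH\le\ep^N$, problem \eqref{boltz} has a unique solution $f_\ep\in C^0([0,T];\HH)$ such that $\la v\ra^{1/2}f_\ep\in L^2([0,T];\HH)$. This solution is nonnegative, and for all $t\in[0,T]$,
\begin{align}\label{rate}
\|f_\ep-M-\ep F_1\|_\HH+\|\rho_\ep-\rho\|_{H^m}+\|\theta_\ep-\theta\|_{H^m}+\|\ep^{-1}u_\ep-u\|_{H^m}\le C\ep^2.
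\end{align}
\end{theorem}

The second theorem describes the long-time behaviour, uniformly in $\ep$.

\begin{theorem}\label{longtime}
Let $(\theta,u)$ be a smooth solution to \eqref{ghost} on $[0,\infty)\times\T^3$ with $\theta>0$. Suppose that $(\theta,u)(t)\to(\theta_\infty,0)$ in $C^\infty(\T^3)$ as $t\to\infty$, for a constant $\theta_\infty>0$. Then $C,N,\ep_0$ and $f_\ep^0$ in Theorem~\ref{asympto} can be chosen independently of $T$. Moreover, there is a constant $\beta>0$ independent of $\ep$ such that for all $t\ge0$,
\begin{align*}
\|f_\ep(t)-M_\ep\|_\HH\le Ce^{-\beta t},
\end{align*}
where $M_\ep$ is the global Maxwellian with the total mass, momentum and energy of $\fein$.
\end{theorem}

\begin{remark}
Theorem~\ref{longtime} covers solutions of arbitrary amplitude. For instance, if $\theta=\theta(t,x_1)$ and $u=\frac25\kappa\na\theta$, then \eqref{ghost} reduces to
\begin{align*}
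\p_t\rho=\tfrac25\kappa_0\,\p_{x_1}\big(\rho^{-3/2}\p_{x_1}\rho\big).
\end{align*}
By the maximum principle and parabolic regularity, every smooth positive datum gives a global solution that tends to its mean in $C^\infty$.
\end{remark}

\begin{remark}
Our constructions commute with the reflections $(x_j,v_j)\mapsto(-x_j,-v_j)$. For symmetric solutions and data, both theorems therefore hold in the cube $(0,\frac12)^3$ with specular reflection. The limit then satisfies the Neumann condition for $\theta$ and the perfect slip condition for $u$. Curved or diffusely reflecting walls are not treated here. The data are well-prepared, since $f^0_\ep$ is built from a truncated Hilbert expansion; see \eqref{data}.
\end{remark}

The parameter $\ep$ is the Knudsen number, and \eqref{boltz} describes the gas on the time scale of heat conduction. A flow of size $\ep$ leaves no trace in the limit $M$ at a given instant. Over this time scale, however, it moves the gas by a distance of order one and changes the temperature field by a finite amount. It is also driven by the thermal stress $\Sigma$, which is absent from the Navier-Stokes-Fourier equations. This is the ghost effect. The system \eqref{ghost} goes back to Kogan, Galkin and Fridlender \cite{KGF}; see also \cite{DEL,Bobylev,SATSB,BLUY} for formal derivations, and \cite{LST1,HT} for its Cauchy theory.

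For linear collision operators that conserve only mass, Zhu \cite{Zhu} proved exponential decay uniformly in $\ep$ and a diffusion limit uniformly in time, for data of any size in bounded domains. For the Boltzmann equation, the classical theory of the diffusive scaling concerns fluctuations of size $\ep$ around a global Maxwellian, and leads to the incompressible Navier-Stokes-Fourier system \cite{DEL,BU,BGL,GSR,Guo06,Briant}. Local Maxwellians of large amplitude were treated by Caflisch \cite{Caflisch} on the Euler time scale, which corresponds to $t=O(\ep)$ in \eqref{boltz}. Limits of the type \eqref{ghost} were obtained from fluid models in \cite{Alazard,LST2}.

The closest kinetic results are those of Huang, Wang, Wang and Yang \cite{HWWY} and of Esposito, Guo, Marra and Wu \cite{EGMW}. The former treats one-dimensional diffusion waves of small amplitude. The latter treats the stationary problem in a bounded domain with diffuse reflection, for a wall temperature whose gradient is small but independent of $\ep$. Small variations of the wall temperature are also considered in \cite{EGKM,Medina}. To our knowledge, Theorem~\ref{asympto} is the first derivation of the full time-dependent system \eqref{ghost} from the Boltzmann equation, and the first derivation of the ghost effect system without a smallness assumption on the temperature variation.

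The main obstacle, which is also central in \cite{EGMW}, appears in the energy estimate around $M$. It contains the term
\begin{align}\label{bad}
\ep^{-1}\int_{\T^3}s\,J\cdot\na\theta\dif x,
\end{align}
where $s$ and $J$ are the perturbations of the entropy and of the momentum. Estimating it directly allows growth like $e^{Ct/\ep}$. We treat the two parts of $J/\ep$ differently. The acoustic part is, up to controlled errors, the time derivative of a displacement field that is one derivative smoother than the pressure. Its contribution to \eqref{bad} disappears when the entropy perturbation is measured at the displaced position. The solenoidal part, corrected by the same displacement, solves a parabolic equation and is estimated in $H^{-1}$. The resulting estimates are triangular, so that $\na\theta$ enters only through Gr\"onwall's inequality.

The use of a modified entropy with elliptic correctors follows \cite{Zhu} and the $L^2$-hypocoercivity method \cite{DMS,EGKM,BCMT}. Different weights in $\ep$ for velocity and temperature were used at the fluid level in \cite{Alazard}. Large velocities are handled by a variant of the splitting of \cite{Caflisch}; see also \cite{GMM}.

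Section~\ref{pre} collects properties of the collision operator, and Section~\ref{stability} contains the stability estimate. Theorems~\ref{asympto} and~\ref{longtime} are proved in Sections~\ref{diffusion} and~\ref{relax}. The linearized fluid system is solved in Appendix~\ref{append}.

\section{Preliminaries}\label{pre}
\subsection{Notations}
Let $I:=[0,T]$ in the setting of Theorem~\ref{asympto} and $I:=[0,\infty)$ in that of Theorem~\ref{longtime}. In the second case, $\theta-\theta_\infty$, $u$ and all their derivatives decay exponentially by Lemma~\ref{expo}. In both cases $\theta$ is bounded above and below, and all derivatives of $\theta,u$ are bounded. The constants $c,C>0$, and those implicit in $\lesssim$, $\simeq$ and $O(\cdot)$, are independent of $\ep$ and of $t\in I$. We always take $\ep$ sufficiently small. The symbol $O_j(X)$ stands for a distribution on $\T^3$ whose $H^j$-norm is $\lesssim X$.

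For $b>0$, let $X_b:=L^2(e^{2b|v|^2}\dif v)$ and $X_b^\pm:=L^2(\la v\ra^{\pm1}e^{2b|v|^2}\dif v)$. The norms of $L^2(\T^3;X_a)$ and $L^2(\T^3;X_a^\pm)$ are $\|\cdot\|_a$ and $\|\cdot\|_{a,\pm}$. We set $\HH^\pm:=H^m(\T^3;X_a^\pm)$ and
\begin{align*}
\tn{R}_t:=\sup\nolimits_{[0,t]}\|R\|_\HH+\|R\|_{L^2([0,t];\HH^+)}.
\end{align*}
The energy estimate uses the weight $W:=\theta/M$, for which we write
\begin{align*}
(G_1,\,G_2):=\int_{\T^3\times\R^3}G_1G_2\,W\dif x\dif v,\qquad \|G\|^2:=(G,\,G),\qquad\|G\|_+:=\|\la v\ra^{1/2}G\|.
\end{align*}
The pairing of $L^2(\T^3)$ is $(\cdot,\cdot)_x$, and $(\cdot,\cdot)_{H^{-1}}:=(\cdot,(1-\Delta)^{-1}\cdot)_x$. The Leray projection $\Le$ acts as the identity on constants. We put $\TT h:=\na\varphi$, where
\begin{align*}
\dv(\theta\na\varphi)=h-\int_{\T^3}h\dif x.
\end{align*}
By elliptic regularity, $\TT$ and its time derivatives are bounded from $H^{j-1}$ to $H^j$ for every $j\ge0$.

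Let $\PP$ be the orthogonal projection in $L^2(M^{-1}\dif v)$ onto Span$\{M,vM,|v|^2M\}$, and $G^\perp:=G-\PP G$. We call $G$ \emph{microscopic} if its moments
\begin{align*}
n:=\int_{\R^3}G\dif v,\qquad J:=\int_{\R^3}vG\dif v,\qquad p:=\frac13\int_{\R^3}|v|^2G\dif v
\end{align*}
vanish. This condition does not involve $M$. Finally, we set
\begin{gather*}
z:=\frac{|v|^2}{2\theta},\qquad s:=\tfrac35p-\theta n,\qquad A:=(v\otimes v)^\circ,\\
\omega:=\tfrac12(\ep\p_t+v\cdot\na_x)\log W=\tfrac1{2\theta}\left(\tfrac72-z\right)(\ep\p_t\theta+v\cdot\na\theta).
\end{gather*}

\begin{lemma}\label{identity}
We have $\PP G=M\left(\frac25pz+J\cdot v+s(z-\frac52)\right)$, and
\begin{align}
\|G\|^2&=\|G^\perp\|^2+\int_{\T^3}\left(\tfrac35p^2+\theta|J|^2+\tfrac52s^2\right)\dif x,\label{identity1}\\
(\omega\PP G,\,\PP G)&=-\tfrac52(s,\,J\cdot\na\theta)_x+O(\ep\|G\|^2).\label{identity2}
\end{align}
\end{lemma}

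\begin{proof}
Since $\rho\theta=1$, both $\theta M\dif v$ and $v_1^2M\dif v$ are probability measures. Under the first one, $z$ and $z^2$ have means $\frac32$ and $\frac{15}4$. Thus $z$ and $z-\frac52$ are orthogonal, and the formula for $\PP G$ and \eqref{identity1} follow. Under the second one the means are $\frac52$ and $\frac{35}4$. By parity, the term $v\cdot\na\theta$ in $\omega$ contributes to \eqref{identity2} the integral over $\T^3$ of
\begin{align*}
J\cdot\na\theta\int_{\R^3}\left(\tfrac72-z\right)\left(\tfrac25pz+s(z-\tfrac52)\right)v_1^2M\dif v=-\tfrac52s\,J\cdot\na\theta.
\end{align*}
The term $\ep\p_t\theta$ gives the error.
\end{proof}

\subsection{Collision estimates}
We use the following classical facts \cite[Chapter~7]{CIP}. One has $L=K-\nu$, where $K$ is an integral operator and $\nu:=\int|v-v_*|M_*\dif v_*\simeq\la v\ra$. The operator $L$ commutes with orthogonal transformations of $v$ and is self-adjoint in $L^2(M^{-1}\dif v)$. Its kernel is the range of $\PP$, and
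\begin{align}\label{gap}
(LG,\,G)\le-c\|G^\perp\|_+^2.
\end{align}
The function $Q(f,g)$ is microscopic. It satisfies, locally uniformly in $b>0$ (see \cite{GPS}),
\begin{align}\label{bilinear}
\|Q(f,g)\|_{X_b^-}\lesssim\|f\|_{X_b}\|g\|_{X_b^+}+\|f\|_{X_b^+}\|g\|_{X_b}.
\end{align}
Since $m\ge2$, expanding in Fourier series gives
\begin{align}\label{algebra}
\|Q(R_1,R_2)\|_{L^2([0,t];\HH^-)}\lesssim\tn{R_1}_t\tn{R_2}_t.
\end{align}
As the temperature ranges over an arbitrary interval, we also need $L$ in spaces where it is not symmetric.

\begin{lemma}\label{inverse}
Fix $(t,x)$ and $0<b<(2\theta)^{-1}$. Then $K$ is compact on $X_b$ and $|Kg|\lesssim e^{-b|v|^2}\|g\|_{X_b}$. The operator $L$ is an isomorphism between the microscopic subspaces of $X_b^+$ and $X_b^-$.
\end{lemma}

\begin{proof}
By scaling we may take $\theta=1$. Grad's estimate (see \cite[Lemma~3]{Guo10}) bounds the kernel of $M^{-1/2}KM^{1/2}$ by
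\begin{align*}
C\left(|v-y|+|v-y|^{-1}\right)e^{-\Theta},\qquad \Theta:=\frac{|v-y|^2}8+\frac{(|v|^2-|y|^2)^2}{8|v-y|^2}\ge\frac{\big||v|^2-|y|^2\big|}4.
\end{align*}
As $|b-\frac14|<\frac14$, the kernel $k_b$ of $e^{b|v|^2}Ke^{-b|v|^2}$ obeys the same bound with $\Theta$ replaced by $c\Theta$. Hence $k_b(v,\cdot)$ is bounded in $L^2$, which gives the pointwise estimate, and
\begin{align*}
\int_{\R^3}\left(|k_b(v,y)|+|k_b(y,v)|\right)\dif y\lesssim\la v\ra^{-1}.
\end{align*}
By Schur's test, $K$ is the norm limit of the Hilbert-Schmidt operators $1_{|v|\le r}K$ as $r\to\infty$.

It follows that $L:X_b^+\to X_b^-$ is Fredholm of index zero. If $b\ge\frac14$, its kernel has dimension five. If $b<\frac14$, its adjoint for the pairing of $L^2(M^{-1}\dif v)$ is $L:X^+_{1/2-b}\to X^-_{1/2-b}$, so its cokernel has dimension five. In both cases the kernel is the range of $\PP$ and the range is the microscopic subspace.
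\end{proof}

Let $\GG$ be the set of $F\in C^\infty(I\times\T^3;X_a)$ such that
\begin{align*}
|\p_{t,x}^\alpha F|\le C_{\alpha,\eta}M^{1-\eta}\quad\text{for all $\alpha$ and all $\eta\in(0,1)$}.
\end{align*}
Let $\GG_0\subset\GG$ be the subset for which each of these bounds holds with an extra factor $e^{-c_{\alpha,\eta}t}$, where $c_{\alpha,\eta}>0$. The two sets coincide if $I$ is bounded. Note that $M\in\GG$, and that its derivatives in $t,x$ belong to $\GG_0$.

\begin{lemma}\label{class}
Both $\GG$ and $\GG_0$ are stable under $\p_t$, $\na_x$, multiplication by $v$, $\PP$ and $F\mapsto L^{-1}F^\perp$. Moreover $Q(\GG,\GG)\subset\GG$ and $Q(\GG,\GG_0)\subset\GG_0$.
\end{lemma}

\begin{proof}
The claim for $Q$ follows from \eqref{bilinear} and $M'M'_*=MM_*$. Only $L^{-1}$ needs a further argument. Let $F\in\GG$ be microscopic and $G:=L^{-1}F$. By \eqref{bilinear}, $L:X_a^+\to X_a^-$ depends smoothly on $\theta$, so $G$ is smooth with values in $X_a$. Lemma~\ref{inverse} with $b=(1-2\eta)/(2\theta)$ and the identity $\nu G=KG-F$ give, for small $\eta$,
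\begin{align*}
\|M^{2\eta-1}G\|_{L^\infty_v}\le C_\eta\|M^{\eta-1}F\|_{L^\infty_v}.
\end{align*}
The constant is uniform in $(t,x)$ by scaling. The derivatives of $G$ are microscopic, and we estimate them inductively from $L\p G=\p F-2Q(\p M,G)$.
\end{proof}

In particular $F_1\in\GG_0$, because $v\cdot\na_xM=\theta^{-1}M(z-\frac52)\,v\cdot\na\theta$ is microscopic. The function $F_1$ is odd in $v$.

\subsection{Macroscopic fluxes}
Define $\hA:=M^{-1}L^{-1}(MA)$. This matrix is even in $v$, and $|\p^\alpha_{t,x}\hA|\lesssim M^{-\eta}$ for all $\alpha$ and $\eta>0$. It is traceless and rotation equivariant, so its integral against any radial function vanishes. We also have
\begin{align}\label{Ahat}
\int\hA\,LG\dif v=\int AG\dif v=\int AG^\perp\dif v,\qquad \int\hA\,\PP G\dif v=0.
\end{align}
The next lemma is the classical computation behind \eqref{ghost}.

\begin{lemma}\label{fluxes}
There are numerical constants $\kappa_0,\lambda_0>0$ and $\gamma_1,\gamma_2\in\R$ such that for any vector $e$ and any vector field $w(x)$,
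\begin{align}\label{transport}
\frac12\int v|v|^2L^{-1}\big(M(z-\tfrac52)\,v\cdot e\big)\dif v=-\kappa\theta e,\qquad \int\hA\,M\,(v\otimes v:\na w)\dif v=-\lambda\theta\,\D w,
\end{align}
and
\begin{align}\label{stress}
\int\hA\,\big(\p_tM+v\cdot\na_xF_1-Q(F_1,F_1)\big)\dif v=\rho(u\otimes u)^\circ-\lambda\D u+\Sigma.
\end{align}
\end{lemma}

\begin{proof}
Write $g_\theta(v):=\theta^{-5/2}g(v/\sqrt\theta)$. Then $M=\mu_\theta$ for the standard Gaussian $\mu$, and $Q(g_\theta,h_\theta)=\theta^{-1/2}Q(g,h)_\theta$. Together with isotropy and \eqref{gap}, this gives \eqref{transport}, which defines $\kappa_0$ and $\lambda_0$. It also shows that $\hA=\theta^{3/2}\mathsf{a}(v/\sqrt\theta)$ and $F_1^\perp=\mathsf{b}_\theta\cdot\na\theta$ for fixed equivariant functions $\mathsf{a},\mathsf{b}$. Counting powers of $\theta$, we find that
\begin{align*}
\int\hA\,\big(v\cdot\na_xF_1^\perp-Q(F_1^\perp,F_1^\perp)\big)\dif v
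\end{align*}
has the form of $\Sigma$. This defines $\gamma_1$ and $\gamma_2$.

The radial function $\p_tM$ does not contribute to \eqref{stress}. For the terms containing $U:=\PP F_1=-u\cdot\na_vM$, we use the translations $\tau_hg:=g(\cdot-hu)$. Differentiating $Q(\tau_hM,\tau_hM)=0$ twice gives $Q(U,U)=-\frac12L((u\cdot\na_v)^2M)$, whence
\begin{align*}
-\int\hA\,Q(U,U)\dif v=\rho(u\otimes u)^\circ.
\end{align*}
Next, $2Q(\tau_hM,\tau_hF_1^\perp)=\tau_h(v\cdot\na_xM)$, while $\int A\,\tau_hF_1^\perp\dif v=0$ since $F_1^\perp$ is odd and microscopic. By \eqref{Ahat},
\begin{align*}
2\int\hA\,Q(\tau_hM-M,\tau_hF_1^\perp)\dif v=\int\hA\,\tau_h(v\cdot\na_xM)\dif v.
\end{align*}
Dividing by $h\to0$ yields $2\int\hA\,Q(U,F_1^\perp)\dif v=-\int\hA\,u\cdot\na_v(v\cdot\na_xM)\dif v$. On the other hand,
\begin{align*}
v\cdot\na_xU=\theta^{-1}M\,(v\otimes v:\na u)-u\cdot\na_v(v\cdot\na_xM)+u\cdot\na_xM,
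\end{align*}
and the last term is radial. Hence $\int\hA\,(v\cdot\na_xU-2Q(U,F_1^\perp))\dif v=-\lambda\D u$, and \eqref{stress} follows.
\end{proof}

\section{Stability estimates}\label{stability}
In this section we linearize \eqref{boltz} around a function $F=M+\ep\widetilde F$, where $\widetilde F=F_1+\ep F_*$ and
\begin{align}\label{Gamma}
\sup_{I\times\T^3}\sum_{|\alpha|\le m}\int_{\R^3}\la v\ra|\p_x^\alpha F_*|^2M^{-1}\dif v\le\Gamma.
\end{align}
The constants depend on $F_*$ only through $\Gamma$. Let $\chi$ be the indicator function of $\{|v|>\ep^{-1/8}\}$. We first study the equation
\begin{align}\label{Geq}
\p_tG+\ep^{-1}v\cdot\na_xG=\ep^{-2}LG+2\ep^{-1}Q(\widetilde F,G)-\ep^{-1}\chi\omega G+S.
\end{align}
The term with $\chi$ removes the cubic growth in $v$ that comes from differentiating the weight.

For fixed $\ep$, this equation is well posed. Indeed, $W^{1/2}G$ solves an equation with principal part $\p_t+\ep^{-1}v\cdot\na_x+\ep^{-2}\nu$. The terms coming from $K$ and $(1-\chi)\omega$ are bounded on $L^2$. By \eqref{bilinear}, the term with $Q$ has size $O(\ep)$ relative to $\ep^{-2}\nu$ in the sense of forms. A contraction argument gives a unique solution with $W^{1/2}G\in C^0(I;L^2)$ and $\|G\|_+\in L^2_{\rm loc}(I)$, and this solution satisfies the energy identity.

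\begin{proposition}\label{entropy}
Let $G$ be such a solution to \eqref{Geq}, with $\|S\|\in L^2_{\rm loc}(I)$. There is a quadratic functional $E_\ep$ of $G$ such that
\begin{align*}
E_\ep\simeq\|G\|^2+\ep^{-2}\|\Le J\|_{H^{-1}}^2,\qquad
\frac{\dif}{\dif t}E_\ep\lesssim E_\ep+\ep^{-2}\|S\|^2.
\end{align*}
\end{proposition}

\begin{proof}
We divide the argument into four steps. Throughout, we write
\begin{align*}
w:=\ep^{-1}J,\qquad\Lambda:=\ep^{-1}\|G^\perp\|_++\|G\|+\|\Le w\|_{H^{-1}}+\ep^{-1}\|S\|.
\end{align*}
The moments of $G$ lie in $C^0_tL^2_x$ and have time derivatives in $L^2_tH_x^{-1}$, locally in time. This justifies the pairings below.

\medskip\noindent\textit{Step 1. Energy estimate and macroscopic equations.}\\
Integrating \eqref{Geq} against $WG$, we get
\begin{align*}
\frac12\frac{\dif}{\dif t}\|G\|^2=\ep^{-2}(LG,\,G)+2\ep^{-1}(Q(\widetilde F,G),\,G^\perp)+\ep^{-1}((1-\chi)\omega G,\,G)+(S,\,G).
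\end{align*}
By \eqref{bilinear}, the second term on the right is $O(\Lambda\|G\|+\ep^{-1}\|G^\perp\|_+^2)$. In the third one we insert $G=\PP G+G^\perp$. We have $|(1-\chi)\omega|\lesssim\ep^{-3/8}$, $\|\omega\PP G\|\lesssim\|G\|$ and $\|\chi\omega\PP G\|\lesssim\ep\|G\|$. Thus \eqref{gap} and \eqref{identity2} give
\begin{align}\label{energy}
\frac12\frac{\dif}{\dif t}\|G\|^2+c\ep^{-2}\|G^\perp\|_+^2\le-\frac52(s,\,w\cdot\na\theta)_x+C\Lambda\|G\|.
\end{align}

The moments of $S-\ep^{-1}\chi\omega G$ against $1,v,|v|^2,\hA$ are $O_0(\ep\Lambda)$, by the Gaussian decay of $M$. Taking moments of \eqref{Geq}, we obtain $\p_tn+\dv w=O_0(\Lambda)$ and
\begin{align}
\tfrac35\p_tp+\dv(\theta w)&=O_{-1}(\Lambda),\label{peq}\\
\p_tw+\ep^{-2}\na p+\ep^{-2}\dv\int AG^\perp\dif v&=O_0(\Lambda).\label{weq}
\end{align}
Since $s=\frac35p-\theta n$, it follows that
\begin{align}\label{seq}
\p_ts+w\cdot\na\theta=O_{-1}(\Lambda).
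\end{align}
To compute the stress in \eqref{weq}, put $Z:=\int\hA G\dif v$. By \eqref{Ahat}, we have $Z=O_0(\|G^\perp\|)$ and
\begin{align*}
\ep^{-2}\int AG^\perp\dif v=\p_tZ+\ep^{-1}\int\hA\,\big(v\cdot\na_xG-2Q(F_1,G)\big)\dif v+O_0(\Lambda).
\end{align*}
In the last integral term, $G^\perp$ contributes $O_{-1}(\Lambda)$. The even part of $\PP G$ contributes nothing, because $\hA$ is even and $F_1$ is odd. By \eqref{transport}, the remaining part $MJ\cdot v$ contributes $-\lambda\theta\D w-D_0w$, where $D_0$ is a multiplication operator whose coefficients are smooth with bounded derivatives. Therefore
\begin{align}\label{viscous}
\p_t(w+\dv Z)+\ep^{-2}\na p=\cA w+O_{-2}(\Lambda),\qquad \cA w:=\dv(\lambda\theta\D w+D_0w).
\end{align}

\medskip\noindent\textit{Step 2. The acoustic displacement.}\\
We introduce
\begin{align*}
\xi:=\tfrac35\TT p=O_1(\|p\|_{L^2}),\qquad Y:=\Le(w+\cA\xi).
\end{align*}
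As $\xi$ is a gradient, $\dv\D\xi=\frac43\na\dv\xi$. Hence $\cA\xi=\na(\frac43\lambda\theta\dv\xi)+\cA_1\xi$ for a differential operator $\cA_1$ of order one, and
\begin{align}\label{Yw}
Y=\Le w+\Le\cA_1\xi=\Le w+O_0(\|G\|).
\end{align}
The field $w-\Le w$ is also a gradient, so $w-\Le w=\TT\big(\dv(\theta w)-\na\theta\cdot\Le w\big)$. Here $\na\theta\cdot\Le w=O_{-1}(\Lambda)$. Using \eqref{peq} and \eqref{Yw}, we arrive at the key relation
\begin{align}\label{key}
w+\p_t\xi=Y+O_0(\Lambda).
\end{align}
Let $\zeta:=\xi\cdot\na\theta$. Then $\zeta=O_1(\|p\|_{L^2})$, and by \eqref{key} and \eqref{seq},
\begin{align*}
\p_t\zeta=-w\cdot\na\theta+O_0(\Lambda+\|Y\|_{L^2}),\qquad \p_t(s-\zeta)=O_{-1}(\Lambda+\|Y\|_{L^2}).
\end{align*}
The functional $E_1:=\frac12\|\zeta\|_{L^2}^2-(s,\,\zeta)_x$ thus satisfies
\begin{align}\label{E1}
\begin{aligned}
\frac{\dif}{\dif t}E_1&=-(\p_t(s-\zeta),\,\zeta)_x-(s,\,\p_t\zeta)_x\\
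&\le(s,\,w\cdot\na\theta)_x+C(\Lambda+\|Y\|_{L^2})\|G\|.
\end{aligned}
\end{align}
Adding $\frac52E_1$ to the energy therefore cancels the singular term in \eqref{energy}. This correction is not small. It nevertheless preserves coercivity, since by \eqref{identity1} and $\|\zeta\|_{L^2}\lesssim\|p\|_{L^2}$,
\begin{align}\label{equiv}
\|G\|^2+5E_1=\|G^\perp\|^2+\int_{\T^3}\left(\tfrac35p^2+\theta|J|^2+\tfrac52(s-\zeta)^2\right)\dif x\simeq\|G\|^2.
\end{align}

\medskip\noindent\textit{Step 3. The solenoidal velocity.}\\
It remains to control $\|Y\|_{L^2}$. We apply $\Le$ to \eqref{viscous} and use \eqref{key} to find
\begin{align}\label{Yeq}
\p_t(Y+\Le\dv Z)=\Le\cA(w+\p_t\xi)+O_{-2}(\Lambda)=\Le\cA Y+O_{-2}(\Lambda).
\end{align}
We also need a rough bound on $\p_tY$. From \eqref{Yw} and \eqref{key} we have $\p_t\xi=O_0(\ep^{-1}\Lambda)$. Differentiating the first identity in \eqref{Yw} and using \eqref{weq}, we get
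\begin{align}\label{rough}
\p_tY=O_{-1}(\ep^{-1}\Lambda).
\end{align}
Now define
\begin{align*}
E_2:=\tfrac12\|Y\|_{H^{-1}}^2+(\dv Z,\,Y)_{H^{-1}}.
\end{align*}
Since $\Le Y=Y$ and $\dv Z=O_{-1}(\ep\Lambda)$, it follows from \eqref{Yeq} and \eqref{rough} that
\begin{align*}
\frac{\dif}{\dif t}E_2&=(\p_t(Y+\Le\dv Z),\,Y)_{H^{-1}}+(\dv Z,\,\p_tY)_{H^{-1}}\\
&\le(\cA Y,\,Y)_{H^{-1}}+C\Lambda\|Y\|_{L^2}+C\Lambda^2.
\end{align*}
As $\dv Y=0$, we have $\cA Y=-(1-\Delta)(\lambda\theta Y)+O_{-1}(\|Y\|_{L^2})$. Moreover $\|Y\|_{H^{-1}}\lesssim\Lambda$ by \eqref{Yw}. Young's inequality then gives
\begin{align}\label{E2}
\frac{\dif}{\dif t}E_2+c\|Y\|_{L^2}^2\le C\Lambda^2.
\end{align}

\medskip\noindent\textit{Step 4. The modified entropy.}\\
For a small constant $\delta>0$, set
\begin{align*}
E_\ep:=\tfrac12\|G\|^2+\tfrac52E_1+\delta E_2.
\end{align*}
We have $|(\dv Z,\,Y)_{H^{-1}}|\le\frac14\|Y\|_{H^{-1}}^2+C\|G\|^2$, so the stated equivalence follows from \eqref{equiv} and \eqref{Yw}. Combining \eqref{energy}, \eqref{E1} and \eqref{E2}, we obtain, with $c,C$ independent of $\delta$,
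\begin{align*}
\frac{\dif}{\dif t}E_\ep+c\ep^{-2}\|G^\perp\|_+^2+c\delta\|Y\|^2_{L^2}
&\le C(\Lambda+\|Y\|_{L^2})\|G\|+C\delta\Lambda^2\\
&\le c\delta\|Y\|_{L^2}^2+C\delta\Lambda^2+C\delta^{-1}\|G\|^2.
\end{align*}
We fix $\delta$ so small that the part $\ep^{-2}\|G^\perp\|_+^2$ of $\Lambda^2$ is absorbed on the left. The remaining terms are $\lesssim E_\ep+\ep^{-2}\|S\|^2$.
\end{proof}

We now remove the cutoff and include derivatives. This costs only a fixed power of $\ep$.

\begin{proposition}\label{linear}
For $R(0)\in\HH$ and $S\in L^2_{\rm loc}(I;\HH^-)$, the equation
\begin{align}\label{Req}
\p_tR+\ep^{-1}v\cdot\na_xR=2\ep^{-2}Q(F,R)+S
\end{align}
has a unique solution in $C^0(I;\HH)\cap L^2_{\rm loc}(I;\HH^+)$. There is a constant $C_0$, depending only on $\theta,u,a,m,\Gamma$, such that for all $t\in I$,
\begin{align*}
\tn{R}_t\le C_0\,\ep^{-5(m+1)}e^{C_0t}\left(\|R(0)\|_\HH+\|S\|_{L^2([0,t];\HH^-)}\right).
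\end{align*}
\end{proposition}

\begin{proof}
Since $K$ is bounded on $X_a$, existence and uniqueness in $L^2(\T^3;X_a)$ follow as for \eqref{Geq}. Let $r>0$. We write $R=G+B$, where $G(0)=0$, $B(0)=R(0)$, the function $G$ solves \eqref{Geq} with the source $\ep^{-2}1_{|v|\le r}KB$, and
\begin{align}\label{Beq}
\p_tB+\ep^{-1}v\cdot\na_xB=\ep^{-2}(1_{|v|>r}K-\nu)B+2\ep^{-1}Q(\widetilde F,B)+\ep^{-1}\chi\omega G+S.
\end{align}
Since $a<(4\sup\theta)^{-1}$, we have
\begin{align*}
\|G\|_{a,+}\lesssim\|G\|,\qquad\|\chi\omega G\|_a\lesssim e^{-c\ep^{-1/4}}\|G\|\lesssim\ep^3\|G\|,\qquad\|1_{|v|\le r}KB\|\le C_r\|B\|_a.
\end{align*}
The couplings are thus bounded, so the system for $(G,B)$ is well posed, and its sum solves \eqref{Req}.

We have $\|1_{|v|>r}KB\|_{a,-}\lesssim r^{-1/2}\|B\|_a$. For a large fixed $r$, the energy estimate for \eqref{Beq} therefore reads
\begin{align}\label{Benergy}
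\frac{\dif}{\dif t}\|B\|_a^2+c\ep^{-2}\|B\|_{a,+}^2\lesssim\ep^2\|S\|_{a,-}^2+\ep^6\|G\|^2.
\end{align}
Proposition~\ref{entropy} gives $\frac{\dif}{\dif t}E_\ep\lesssim E_\ep+\ep^{-6}\|B\|_a^2$. Adding $\ep^{-5}$ times \eqref{Benergy}, we find
\begin{align*}
\frac{\dif}{\dif t}\left(E_\ep+\ep^{-5}\|B\|_a^2\right)+\|B\|_{a,+}^2\lesssim E_\ep+\ep^{-3}\|S\|_{a,-}^2.
\end{align*}
By Gr\"onwall's inequality,
\begin{align}\label{zero}
\sup\nolimits_{[0,t]}\|R\|_a^2+\int_0^t\|R\|_{a,+}^2\lesssim\ep^{-6}e^{Ct}\Big(\|R(0)\|_a^2+\int_0^t\|S\|_{a,-}^2\Big).
\end{align}
For $|\alpha|\le m$, the function $\p_x^\alpha R$ solves \eqref{Req} with the source $\p_x^\alpha S$ plus a commutator. By \eqref{bilinear} and \eqref{Gamma}, the $\|\cdot\|_{a,-}$-norm of this commutator is $\lesssim\ep^{-2}\sum_{|\alpha'|<|\alpha|}\|\p_x^{\alpha'}R\|_{a,+}$. We conclude by applying \eqref{zero} inductively, with difference quotients to justify the differentiation.
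\end{proof}

\section{Diffusion asymptotics}\label{diffusion}
To compensate for the loss in Proposition~\ref{linear}, we need approximate solutions of arbitrary accuracy. Put $F_0:=M$ and $F_{-1}:=0$.

\begin{lemma}\label{hilbert}
There are functions $F_k\in\GG_0$, $k\ge2$, such that $F_k(-v)=(-1)^kF_k(v)$ and, for all $k\ge1$,
\begin{align}\label{hierarchy}
LF_k=S_k:=\p_tF_{k-2}+v\cdot\na_xF_{k-1}-\sum_{i=1}^{k-1}Q(F_i,F_{k-i}).
\end{align}
\end{lemma}

\begin{proof}
The case $k=1$ holds by the definition of $F_1$. We always set $F_k^\perp:=L^{-1}S_k^\perp$. It remains to choose the moments $(n_k,J_k,p_k)$ of $F_k$ so that every $S_k$ is microscopic. We take $J_k=0$ for even $k$ and $n_k=p_k=0$ for odd $k$, which gives the parity. In view of \eqref{Ahat}, the remaining conditions are, for even $k\ge0$,
\begin{align}\label{solvability}
\left\{
\begin{aligned}
\ &\p_tn_k+\dv J_{k+1}=0,\qquad 3\p_tp_k+\dv\int v|v|^2F_{k+1}\dif v=0,\\
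\ &\p_tJ_{k+1}+\na p_{k+2}+\dv\int\hA\,S_{k+2}\dif v=0.
\end{aligned}
\right.
\end{align}
For $k=0$ we have $(n_0,J_1,p_0)=(\rho,\rho u,1)$. By Lemma~\ref{fluxes}, \eqref{solvability} is then exactly \eqref{ghost}, where $p_2$ is $\varpi+\frac13\rho|u|^2$ minus its mean.

Let $k\ge2$ be even. Suppose that $F_0,\ldots,F_{k-1}$ and a function $p_k$ of mean zero have been chosen, and call a term \emph{known} if it depends only on them. The unknowns are $n:=n_k$, $J:=J_{k+1}$ and $p_{k+2}$. Below, $D_j$ and $D_j'$ denote linear differential operators in $x$ of order at most $j$ with known coefficients. By Lemma~\ref{identity},
\begin{align*}
F_k&=-\theta n\,M(z-\tfrac52)+{\rm known},\\
F_{k+1}&=MJ\cdot v-\theta L^{-1}\big(M(z-\tfrac52)\,v\cdot\na n\big)+n\Psi+{\rm known},
\end{align*}
where $\Psi\in\GG_0$ is known. Then \eqref{transport} gives
\begin{align*}
\frac15\int v|v|^2F_{k+1}\dif v&=\theta J+\tfrac25\kappa\theta^2\na n+D_0n+{\rm known},\\
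-\int\hA\,S_{k+2}\dif v&=\lambda\theta\D J+D_0'J+D_2n+{\rm known}.
\end{align*}
In the second line we used that the unknown part of $F_k$ is radial. For this reason $\p_tn$ does not appear, and neither does the term of $Q(F_2,F_2)$ that is quadratic in $n$ when $k=2$.

Thus \eqref{solvability} is a system of the form \eqref{lin}, and $h_1$ has mean zero because $p_k$ does. Lemma~\ref{parabolic} provides a smooth solution such that $n$ and $\Le J$ vanish at $t=0$ and $p_{k+2}$ has mean zero.

If $I=[0,\infty)$, the known sources decay exponentially by induction. So do the coefficients of $D_0$ and $D_0'$, since each of their terms contains $\na\theta$ or $F_1$. By Lemma~\ref{parabolic}, the functions $n,J,p_{k+2}$ and all their derivatives decay exponentially. Lemma~\ref{class} now shows that $F_k,F_{k+1}\in\GG_0$.
\end{proof}

For $N\ge3$, let $F^N:=\sum_{k=0}^N\ep^kF_k$. By \eqref{hierarchy}, uniformly on $I$,
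\begin{align}\label{residual}
S^N:=\ep^{-2}Q(F^N,F^N)-\p_tF^N-\ep^{-1}v\cdot\na_xF^N\quad\text{satisfies}\quad\|S^N\|_\HH\le C_N\ep^{N-1}.
\end{align}
The function $F^N$ may change sign, but its negative part is very small. Take $\eta=(2N+2)^{-1}$. We have $|F^N-M|\le C_N\ep M^{1-\eta}$, so $F^N<0$ is possible only where $C_N\ep M^{-\eta}>1$. Hence
\begin{align*}
F^N\ge-(C_N\ep M^{-\eta})^{N+1}M=-(C_N\ep)^{N+1}M^{1/2}.
\end{align*}
For small $\ep$, it follows that
\begin{align}\label{data}
f_\ep^0:=F^N|_{t=0}+\ep^Ne^{-|v|^2/(4\sup\theta)}\ge0.
\end{align}

\begin{proposition}\label{nonlinear}
Let $c_1>0$ and let $t_\ep$ be the right endpoint of $I\cap[0,c_1|\log\ep|]$. There is an integer $N\ge7$ such that the following holds for small $\ep$. If $\fein\ge0$ and $\|\fein-f_\ep^0\|_\HH\le\ep^N$, then \eqref{boltz} has a unique solution in $C^0([0,t_\ep];\HH)\cap L^2([0,t_\ep];\HH^+)$. It is nonnegative, and
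\begin{align*}
\tn{f_\ep-F^N}_{t_\ep}\le\ep^7.
\end{align*}
\end{proposition}

\begin{proof}
We apply Proposition~\ref{linear} with $F=F^N$, so that $F_*=F_2+\ep F_3+\cdots$. If $\ep$ is small depending on $N$, then \eqref{Gamma} holds with $\Gamma$ independent of $N$. The constant $C_0$ is therefore independent of $N$. On $[0,t_\ep]$, the solution operator of \eqref{Req} has norm at most $\ep^{-k}$, where $k:=5m+6+C_0c_1$. We fix $N\ge2k+10$.

The remainder $R:=f_\ep-F^N$ has to solve \eqref{Req} with $S=S^N+\ep^{-2}Q(R,R)$. By \eqref{residual} and \eqref{data},
\begin{align*}
\|R(0)\|_\HH+\|S^N\|_{L^2([0,t_\ep];\HH^-)}\le\ep^{N-2}.
\end{align*}
By \eqref{algebra}, the associated fixed point map $\Phi$ satisfies, for $t\le t_\ep$,
\begin{align*}
\tn{\Phi R}_t&\le\ep^{N-2-k}+C\ep^{-2-k}\tn{R}_t^2,\\
\tn{\Phi R_1-\Phi R_2}_t&\le C\ep^{-2-k}\tn{R_1+R_2}_t\tn{R_1-R_2}_t.
\end{align*}
It is a contraction on the ball of radius $2\ep^{N-2-k}\le\ep^7$. Any solution in the stated class stays in this ball, by the first inequality and the continuity of $t\mapsto\tn{R}_t$. This proves existence and uniqueness.

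For the sign, write $f_\ep=f_+-f_-$ and let $Q^+$ be the gain part of $Q$. Then
\begin{align*}
(\ep^2\p_t+\ep v\cdot\na_x)f_-\le2Q^+(f_+,f_-)-f_-\int|v-v_*|(f_+-f_-)(v_*)\dif v_*.
\end{align*}
We integrate against $\la v\ra^2$ and use the conservation of energy in collisions. This gives
\begin{align*}
\ep^2\frac{\dif}{\dif t}\int\la v\ra^2f_-\dif x\dif v\le\int|v-v_*|\la v_*\ra^2f_-(v)|f_\ep(v_*)|\dif x\dif v\dif v_*\lesssim\|f_\ep\|_\HH\int\la v\ra^2f_-\dif x\dif v.
\end{align*}
Since $f_-$ vanishes initially, it vanishes for all times.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{asympto}]
We use Proposition~\ref{nonlinear} with $c_1=1$, so that $t_\ep=T$ for small $\ep$. Then
\begin{align*}
f_\ep=M+\ep F_1+\ep^2F_2+O(\ep^3)\quad{\rm in\ }\HH.
\end{align*}
As $F_1$ is odd and $F_2$ is even, the mass, momentum and energy densities of $f_\ep$ are $\rho+O(\ep^2)$, $\ep\rho u+O(\ep^3)$ and $\frac32+O(\ep^2)$ in the algebra $H^m$. This implies \eqref{rate}.
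\end{proof}

\section{Long-time asymptotics}\label{relax}
Proposition~\ref{nonlinear} reaches times of order $|\log\ep|$. By then $f_\ep$ is within a high power of $\ep$ of $M_\infty:=\lim_{t\to\infty}M$, and the linear theory near $M_\infty$ can take over.

Let $L_\infty:=2Q(M_\infty,\cdot)$. We recall the classical estimate (see \cite{Kawashima}) that, in the operator norm of $L^2(M_\infty^{-1}\dif v)$,
\begin{align*}
\big\|e^{t(L_\infty-iv\cdot k)}\big\|\le Ce^{-ct|k|^2/(1+|k|^2)}\quad\text{for all $t\ge0$ and $k\in\R^3$}.
\end{align*}
Let $\Pi$ be the orthogonal projection of $L^2(\T^3\times\R^3,M_\infty^{-1}\dif x\dif v)$ onto the $x$-independent elements of the kernel of $L_\infty$. We rescale the estimate above for the nonzero Fourier modes and use \eqref{gap} for the zero mode. This gives $\beta_0>0$ such that on this space, for all $\ep\in(0,1]$,
\begin{align}\label{semigroup}
\big\|e^{t(\ep^{-2}L_\infty-\ep^{-1}v\cdot\na_x)}(1-\Pi)\big\|\le Ce^{-2\beta_0t}.
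\end{align}

\begin{proof}[Proof of Theorem~\ref{longtime}]
We treat the two ranges of time in turn.

\medskip\noindent\textit{Step 1. Up to a logarithmic time.}\\
Choose $c_2>0$ such that $M-M_\infty,F_1,\ldots,F_6$ are $O(e^{-c_2t})$ in $\HH$. We apply Proposition~\ref{nonlinear} with $c_1:=7/c_2$, so that $e^{-c_2t_\ep}=\ep^7$. All the $F_k$ are bounded on $I$. Hence \eqref{rate} holds on $[0,t_\ep]$ as before, and on this interval
\begin{align*}
\|f_\ep(t)-M_\infty\|_\HH\lesssim e^{-c_2t}+\ep^7\le2e^{-c_2t}.
\end{align*}
The total mass, momentum and energy are conserved. Evaluating them at $t_\ep$, we get $\|M_\ep-M_\infty\|_{\HH^+}\lesssim\ep^7$. Therefore
\begin{align}\label{early}
\|f_\ep(t)-M_\ep\|_\HH\lesssim e^{-c_2t}\quad{\rm for\ }t\le t_\ep.
\end{align}

\medskip\noindent\textit{Step 2. Beyond the logarithmic time.}\\
Consider \eqref{Req} with $F=M_\infty$, a microscopic source $S$, and a datum with zero total mass, momentum and energy. We claim that
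\begin{align}\label{late}
\tn{e^{\beta_0t}R}_\infty\lesssim\ep^{-2}X,\qquad X:=\|R(0)\|_\HH+\|e^{\beta_0t}S\|_{L^2(\R_+;\HH^-)}.
\end{align}
We split $R=G+B$ as in the proof of Proposition~\ref{linear}. Now $\omega=0$ and $\widetilde F=0$, and the equations commute with $\na_x$. The energy estimate for \eqref{Beq} gives $\tn{e^{\beta_0t}B}_\infty\lesssim X$. The total moments of $G$ are opposite to those of $B$, so $\Pi G$ is controlled by $B$. The part $(1-\Pi)G$ is given by Duhamel's formula with the source $\ep^{-2}1_{|v|\le r}KB$. Then \eqref{semigroup} and Young's convolution inequality yield \eqref{late}.

The function $R(t):=f_\ep(t_\ep+t)-M_\ep$ has to solve this problem with
\begin{align*}
S=\ep^{-2}Q\big(R+2(M_\ep-M_\infty),R\big),\qquad\|R(0)\|_\HH\lesssim\ep^7.
\end{align*}
By \eqref{late} and \eqref{bilinear}, the fixed point map preserves a ball of radius $C\ep^5$ for the norm $\tn{e^{\beta_0t}\,\cdot}_\infty$, and its Lipschitz constant there is $O(\ep)$. So $f_\ep$ extends to all times, and it is unique and nonnegative as in Proposition~\ref{nonlinear}. For $t\ge t_\ep$,
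\begin{align*}
\|f_\ep(t)-M_\ep\|_\HH\lesssim\ep^5e^{-\beta_0(t-t_\ep)}=e^{-5c_2t_\ep/7}e^{-\beta_0(t-t_\ep)}.
\end{align*}
Together with \eqref{early}, this is the asserted decay with $\beta:=\min\{\beta_0,5c_2/7\}$. Finally, $M-M_\ep$ and $F_1$ are $O(\ep^7)$ in $\HH$ for $t\ge t_\ep$, so \eqref{rate} holds for these times as well.
\end{proof}

\appendix
\section{The linearized ghost effect system}\label{append}
Let $D_0,D_0'$ be multiplication operators and $D_2$ a differential operator in $x$ of order at most two, all with smooth coefficients on $I\times\T^3$. Let $h_1,h_2$ be smooth, with $h_1$ of mean zero. We consider the system
\begin{align}\label{lin}
\left\{
\begin{aligned}
\ &\p_tn+\dv J=0,\qquad\dv\left(\theta J+\tfrac25\kappa\theta^2\na n+D_0n\right)=h_1,\\
\ &\p_tJ+\na q=\dv\left(\lambda\theta\D J+D_0'J+D_2n+h_2\right).
\end{aligned}
\right.
\end{align}
Exponential rates below may depend on the order of the derivative.

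\begin{lemma}\label{parabolic}
For any smooth initial values of $n$ and $\Le J$ with mean zero, \eqref{lin} has a unique smooth solution on $I\times\T^3$ such that $q$ has mean zero.

Suppose that $I=[0,\infty)$ and that, in $C^\infty(\T^3)$ as $t\to\infty$, $\theta$ tends to $\theta_\infty$, the coefficients of $D_0,D_0'$ tend to zero, those of $D_2$ stay bounded, and $h_1,h_2$ decay exponentially. Then $n,J$ decay exponentially in $C^\infty(\T^3)$. If, moreover, all time derivatives of the coefficients are bounded in $C^\infty(\T^3)$ and those of $h_1,h_2$ decay exponentially, then $n,J,q$ decay exponentially together with all their derivatives.
\end{lemma}

\begin{proof}
Let $Y:=\Le J$. The second equation of \eqref{lin} is equivalent to
\begin{align}\label{JY}
J=Y+\TT\Big(h_1-\na\theta\cdot Y-\dv\left(\tfrac25\kappa\theta^2\na n+D_0n\right)\Big).
\end{align}
In particular, for $j\ge1$,
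\begin{align*}
\|J-Y\|_{H^j}\lesssim\|Y\|_{H^{j-1}}+\|n\|_{H^{j+1}}+\|h_1\|_{H^{j-1}}.
\end{align*}
The same equation gives
\begin{align*}
\theta\dv J=h_1-\na\theta\cdot J-\dv\left(\tfrac25\kappa\theta^2\na n+D_0n\right).
\end{align*}
We insert this in the first equation and apply $\Le$ to the third one. With $J$ defined by \eqref{JY}, the system becomes
\begin{align}\label{nY}
\p_tn-\tfrac25\kappa\theta\Delta n=\ell_1(n,Y)+h_3,\qquad \p_tY-\Le\dv(\lambda\theta\na Y)=\ell_2Y+\ell_3n+h_4.
\end{align}
Here $h_3,h_4$ are smooth and linear in $h_1,h_2$, and the linear operators $\ell_i$ satisfy
\begin{gather*}
\|\ell_1(n,Y)\|_{H^j}\lesssim\|n\|_{H^{j+1}}+\|Y\|_{H^j},\\
\|\ell_2Y\|_{H^{j-1}}\lesssim\|Y\|_{H^j},\qquad\|\ell_3n\|_{H^{j-1}}\lesssim\|n\|_{H^{j+2}}.
\end{gather*}
The means of $n$ and $Y$ remain zero. Let $\mathcal{N}:=\|n\|_{H^{j+1}}^2+\delta\|Y\|_{H^j}^2$. If $\delta>0$ is small, the contribution of $\ell_3$ is absorbed by the dissipation, and
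\begin{align}\label{Nest}
\frac{\dif}{\dif t}\mathcal{N}+c\left(\|n\|_{H^{j+2}}^2+\delta\|Y\|_{H^{j+1}}^2\right)\le C_j(t)\,\mathcal{N}+C\left(\|h_3\|_{H^j}^2+\|h_4\|_{H^{j-1}}^2\right),
\end{align}
with $C_j$ locally bounded. The Galerkin method gives a unique solution for every $j$, and it is smooth by \eqref{nY}. We recover $q$ from the third equation of \eqref{lin}.

The factor $C_j(t)$ comes only from $\ell_1$, $\ell_2$ and the spatial derivatives of $\kappa\theta$ and $\lambda\theta$. Each of these terms contains $\na\theta$, a coefficient of $D_0$ or $D_0'$, or a derivative of one of these. Under the additional assumptions we thus have $C_j(t)\to0$, and \eqref{Nest} gives exponential decay. The last assertion follows by differentiating \eqref{nY} and \eqref{JY} in time.
\end{proof}

\begin{lemma}\label{expo}
Under the assumptions of Theorem~\ref{longtime}, the functions $\theta-\theta_\infty$, $u$ and $\na\varpi$ decay exponentially, together with all their derivatives.
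\end{lemma}

\begin{proof}
We write \eqref{ghost} in the unknowns $(\rho,\rho u)$ and differentiate it in $x_i$. The pair $(n,J):=\p_{x_i}(\rho,\rho u)$ has mean zero and solves a system of the form \eqref{lin} with $h_1=0$ and $h_2=0$. Every term in the coefficients of $D_0,D_0'$ contains $\na\theta$ or $u$, so these coefficients tend to zero. By Lemma~\ref{parabolic}, $\na\rho$ and $\na(\rho u)$ decay exponentially in $C^\infty(\T^3)$. The means of $\rho$ and $\rho u$ are conserved, so $\theta-\theta_\infty$ and $u$ decay in the same way.

The equations express $\p_t\rho$ and $\p_t\Le(\rho u)$ through spatial derivatives, and
\begin{align*}
\rho u=\Le(\rho u)+\TT\big(\tfrac25\dv(\kappa\na\theta)-\na\theta\cdot\Le(\rho u)\big).
\end{align*}
The decay of the time derivatives follows by induction, and that of $\na\varpi$ follows from the momentum equation.
\end{proof}

\end{document}
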